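\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\LL}{\mathscr{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\nn}{\mathsf{n}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\D}{\langle D\rangle}
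\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[The ultraviolet catastrophe]{The ultraviolet catastrophe for Hamiltonian perturbations of degenerate Ornstein-Uhlenbeck operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the cubic Schr\"odinger and wave equations on the torus of dimension two or three, with friction and white noise at a fixed temperature acting on finitely many Fourier modes. Without the cubic term, these modes form a hypoelliptic Ornstein-Uhlenbeck process, which returns to equilibrium exponentially fast. We prove that the nonlinear equations have no invariant measure with a finite moment of high order in a high Sobolev norm. We deduce a transfer to arbitrarily high frequencies from every smooth initial datum: almost surely, along a global solution, the time average of a power of the Sobolev norm above any given frequency tends to infinity. The main step extends the trace identity satisfied by the covariance of an Ornstein-Uhlenbeck process, as a bound on the Fisher information, to invariant measures of these infinite-dimensional equations.
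\end{abstract}

\maketitle

\section{Introduction}

\subsection{Ornstein-Uhlenbeck operators and heat baths}
Consider on $\R^n$ the operator
$$P=\tfrac12\Tr(Q\nabla^2)+\la By,\nabla\ra ,\qquad Q=Q^T\geq0 .$$
If the Kalman rank condition holds and the eigenvalues of $B$ have negative real parts, $P$ has a Gaussian invariant density $\rho$, with covariance $Q_\infty$. Ottobre, Pavliotis and Pravda-Starov~\cite{OPPS} reduce $P$ to a quadratic operator with zero singular space, and obtain resolvent estimates and exponential return to equilibrium, however small the rank of $Q$. Their reduction uses the identity $\Tr(QQ_\infty^{-1})=-2\Tr B$ \cite[Section~3.1]{OPPS}, which can be written as
\begin{equation}\label{trace}
\frac12\int|Q^{\frac12}\nabla\log\rho|^2\rho\,dy=-\Tr B .
\end{equation}
At equilibrium, the noise creates as much entropy as the friction removes.

One of the main reasons to study degenerate diffusions is that they describe Hamiltonian systems which touch a heat bath through a few degrees of freedom. For finite systems, return to equilibrium is known well beyond the linear case, see e.g.~\cite{EPR,HN}. This article is about a nonlinear field. Since Rayleigh and Jeans, one expects a bath acting on a few modes to heat up all the others, so that no regular equilibrium can exist. This is the ultraviolet catastrophe. It does not follow from the balance of energy, because the friction is able to remove everything that the noise injects. It actually does so for the linear equation and for each Galerkin truncation of the nonlinear one. Nor does it follow from the roughness of the Gibbs measure, as other invariant measures might exist.

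We prove a form of the ultraviolet catastrophe for the cubic Schr\"odinger and wave equations in dimensions two and three. There is no invariant measure with a high Sobolev moment (Theorem~\ref{main}), and the high frequencies of every smooth global solution diverge in time average (Theorem~\ref{cascade}). No parameter is assumed to be small or large.

A one-dimensional wave equation coupled to finitely many reservoirs was studied by Rey-Bellet and Thomas~\cite{RBT}, who constructed the dynamics and proved the invariance of the Gibbs measure. Its ultraviolet truncations are treated in~\cite{WT}. The ergodic theorems for dispersive equations in~\cite{DO,Tol}, and the recent ones with degenerate noise in dimension three~\cite{LL,LLS}, use a friction acting on all the modes. With partial damping, existence and non-existence of invariant measures have been studied in finite dimension~\cite{BL,DFKY,Hot}, and cascades in solvable linear models~\cite{MSV}.

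Concerning Sobolev norms, particular growing solutions of the isolated Schr\"odinger equation are constructed in~\cite{CKSTT}, and particular diverging ones in the preprint~\cite{Chen}. Lower bounds in the limit of small viscosity are obtained in~\cite{HK}. For finite-dimensional random forces, controllability shows that trajectories are almost surely unbounded~\cite{BDP,DN}. This last property is shared by ergodic Ornstein-Uhlenbeck processes, so it does not rule out an equilibrium. We know of no earlier result which rules one out for the equations considered here.

\subsection{Setting of the problem}
Let $d\in\{2,3\}$, and equip $(\R/2\pi\Z)^d$ with its normalized measure. We fix a temperature $T>0$, a finite set $\cZ\subset\Z^d$ such that
\begin{equation}\label{gen}
0\in\cZ,\qquad \cZ\text{ generates the group }\Z^d,
\end{equation}
and constants $\gamma_k>0$, $k\in\cZ$. The first equation is, with $\kappa\in\R\setminus\{0\}$,
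\begin{equation}\label{S}\tag{S}
du=(i\Delta u-i\kappa|u|^2u)\,dt+\sum_{k\in\cZ}\big(-\gamma_k\hat u_k\,dt+\sqrt{2T\gamma_k}\,(dW_k+i\,dW_k')\big)e^{ik\cdot x}.
\end{equation}
The second one is, for real $u$ and $v$,
\begin{equation}\label{W}\tag{W}
du=v\,dt,\qquad dv=(\Delta u-u-u^3)\,dt+\sum_j\big(-\la v,g_j\ra\,dt+\sqrt{2T}\,dW_j\big)g_j,
\end{equation}
where the $g_j$ are the functions $\sqrt{\gamma_k}\cos(k\cdot x)$ and $\sqrt{\gamma_k}\sin(k\cdot x)$, $k\in\cZ$. All the Brownian motions are real, standard and independent.

We write $\D=(1-\Delta)^{1/2}$ and $\la f,g\ra=\re\int f\bar g$. The complex Sobolev space $H^s$, with norm $\|\cdot\|_s$, is regarded as a real Hilbert space. We denote by $\Pi_N$ the projection on the frequencies $|k|\le N$ and by $E_N$ its range, with the Euclidean structure of $H^0$. We set $\Pi_N^\perp=1-\Pi_N$ and $\cT=\bigcup_NE_N$. A \emph{test function} is a function $\phi\circ\Pi_N$ with $\phi\in C_0^\infty(E_N)$.

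The unknown is $X=u$ for \eqref{S}. For \eqref{W}, we identify the pair $(u,v)$ with $X=\D^{1/2}u+i\D^{-1/2}v$. Set respectively
$$\cE=\frac12\int|u|^2,\qquad \cE=\int\frac12\big(v^2+|\nabla u|^2+u^2\big)+\frac14u^4 .$$
Let the vectors $\sigma_j\in\cT$ be $\sqrt{\gamma_k}e^{ik\cdot x}$ and $i\sqrt{\gamma_k}e^{ik\cdot x}$ for \eqref{S}, and $(0,g_j)$ for \eqref{W}. Let $\partial_j$ be the derivative along $\sigma_j$. Then $\ell_j=\partial_j\cE$ is a linear form, and both equations read
\begin{equation}\label{sde}
dX=b(X)\,dt+\sqrt{2T}\sum_j\sigma_j\,dW_j,\qquad b=F-\sum_j\ell_j\sigma_j ,
\end{equation}
where the Hamiltonian vector field $F$ satisfies $F\cE=0$. Here and below, vector fields act on functions as derivations. With $\Lambda=\D^2$ for \eqref{S} and $\Lambda=\D$ for \eqref{W}, the map $X\mapsto b(X)+i\Lambda X$ is a continuous cubic polynomial on $H^s$ for all $s\geq2$. Hence \eqref{sde} has a unique maximal solution in $H^s$, defined on an interval $[0,t_*)$ and depending continuously on the initial datum. The tame product estimate gives
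\begin{equation}\label{blow}
t_*<\infty\ \Longrightarrow\ \int_0^{t_*}\|X\|_2^2\,dt=\infty .
\end{equation}
A probability measure $\nu$ on $H^s$ is \emph{invariant} if the solution with initial law $\nu$ is almost surely global and has law $\nu$ at all times.

The generator of \eqref{sde} is
$$\LL=F+\sum_j(T\partial_j^2-\ell_j\partial_j)=\tfrac12\Tr(Q\nabla^2)+\la b,\nabla\ra,\qquad Q=2T\sum_j\sigma_j\otimes\sigma_j .$$
If the cubic term is removed, its restriction to the forced modes belongs to the class studied in~\cite{OPPS}, and is degenerate in the case \eqref{W}. We always take $N$ so large that $\sigma_j\in E_N$, and put $b_N=\Pi_Nb|_{E_N}$. With $\tau=\sum_j\ell_j(\sigma_j)>0$ and $|\ell|^2=\sum_j\ell_j^2$, we have
\begin{equation}\label{tau}
\dv b_N=-\tau,\qquad \LL\cE=T\tau-|\ell|^2 .
\end{equation}

Let $\cV$ be the space of polynomial vector fields of degree at most $3$ which are continuous from $H^{s+2}$ to $H^s$ for all $s\geq2$. We write $[h,h']=Dh'\,h-Dh\,h'$. In the case \eqref{S}, a \emph{shear} is a constant vector field $e\in\cT$. In the case \eqref{W}, it is a vector field
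$$h(u,v)=e+(0,f_1u+f_2u^2),$$
with $e\in\cT$ and $f_1,f_2$ real trigonometric polynomials. Shears form a subspace of $\cV$, and $[F,h]\in\cV$ for every shear $h$.

All our results come from the following statement, proved in Section~\ref{elements}.

\begin{proposition}\label{key}
There exist absolute constants $s_0\geq6$ and $p_0\geq24$ with the following property. If $\nu$ is an invariant measure on $H^{s_0}$ such that
\begin{equation}\label{moment}
\int\|X\|_{s_0}^{p_0}\,d\nu<\infty,
\end{equation}
then $\int(T\partial_j\phi-\ell_j\phi)\,d\nu=0$ for all $j$ and all test functions $\phi$.
\end{proposition}

In finite dimension, this follows from the analogue of \eqref{trace}, from \eqref{tau} and from the case of equality in the Cauchy-Schwarz inequality. Here $\nu$ has no density, and entropy could leak to infinite frequencies. We shadow the solution by a finite-dimensional process carrying a very small additional noise. A normal form for the linearized equation shows that a noise of trace class is enough, and this is where $d\le3$ is needed. A hypoellipticity argument then shows that the additional noise and the shadowing do not spoil the entropy bound.

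Several ingredients are borrowed. The relation between Fisher information and volume contraction in finite dimension is found in~\cite{Bax,BBPS}. Entropy and commutators were used to identify stationary states of lattice systems by Fritz~\cite{Fritz}, and the integration by parts formula that we propagate is the classical KMS condition, see~\cite{AS}. The shadowing is inspired by asymptotic coupling~\cite{GMR}, and the normal form by the decoupling of hyperbolic systems~\cite{Taylor}. We also use semiclassical measures~\cite{LP}, the generation of modes by brackets~\cite{AgS,HM}, and a periodic version of the interaction Morawetz functional~\cite{Mor}.

\section{Main results}

\subsection{Absence of regular equilibria}

\begin{theorem}\label{main}
Let $d\in\{2,3\}$ and assume \eqref{gen}. Then neither \eqref{S} nor \eqref{W} has an invariant measure on $H^{s_0}$ satisfying \eqref{moment}.
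\end{theorem}

\begin{proof}
Let $\nu$ be such a measure. For $h\in\cV$, set $\delta_h\phi=Th\phi-(h\cE)\phi$. Let $\cN$ be the space of those $h\in\cV$ for which
\begin{equation}\label{kms}
\int\delta_h\phi\,d\nu=0
\end{equation}
for all test functions $\phi$. If $h\in\cN$, then \eqref{kms} also holds for every $\phi\in C^1(H^4)$ such that $\phi$ and $D\phi$ are $O((1+\|X\|_4)^6)$. Indeed, it holds for $\phi\circ\Pi_N$ by truncation and regularization, and we let $N\to\infty$ by dominated convergence. This class contains $\delta_{h'}\phi$ when $h'\in\cV$ and $\phi$ is a test function. Since
$$\delta_h\delta_{h'}\phi-\delta_{h'}\delta_h\phi=T\delta_{[h,h']}\phi\quad\text{on }H^6,$$
the bracket of two elements of $\cN$ belongs to $\cN$ whenever it belongs to $\cV$.

Proposition~\ref{key} says that $\sigma_j\in\cN$. We also have $F\in\cN$, because $F\cE=0$, $\int\LL\phi\,d\nu=0$ and $\LL\phi=F\phi+\sum_j\delta_{\sigma_j}\partial_j\phi$. By Lemma~\ref{bracket} below, $\cN$ contains $\cT$. We now take $h=f$, $\phi=\la u,f\ra$ for \eqref{S}, and $h=(0,f)$, $\phi=\la v,f\ra$ for \eqref{W}, with $f$ a real trigonometric polynomial. Then \eqref{kms} gives $\int\phi^2d\nu=T\|f\|_0^2$. Summing over an infinite orthonormal family contradicts \eqref{moment}.
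\end{proof}

\begin{remark}
Some assumption like \eqref{gen} is necessary: if $\cZ=\{0\}$, the density $e^{-\cE/T}$ on the constant functions defines an invariant measure. No arithmetic property of the frequencies is used, and the proofs apply to any flat torus.
\end{remark}

\begin{remark}
For \eqref{S}, when $\cZ$ consists of $0$ and a basis of $\Z^d$, Theorem~\ref{main} also holds with a different temperature $T_k>0$ on each mode. Let $\theta$ be the affine function equal to $1/T_k$ on $\cZ$. The equation has the form \eqref{sde} with $T=1$ and $\cE=\frac12\sum_k\theta(k)|\hat u_k|^2$, a combination of mass and momentum. The sign of $\cE$ is used neither above nor in Section~\ref{elements}, and we reach the impossible conclusion that $\theta(k)\int|\hat u_k|^2d\nu=2$ for all $k\in\Z^d$.
\end{remark}

\subsection{Growth of Sobolev norms}
In the rest of this section, $s=s_0+1$.

\begin{proposition}\label{growth}
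For every initial datum in $H^s$, almost surely on the event $\{t_*=\infty\}$,
$$\lim_{t\to\infty}\frac1t\int_0^t\|X\|_s^{p_0}\,dt'=\infty .$$
\end{proposition}

\begin{proof}
For $\phi\geq0$ bounded and continuous on $H^{s_0}$, let $P_t\phi(y)=\E_y[\phi(X_t)]$, where all functions of $X_t$ are set to zero for $t\geq t_*$. By Fatou's lemma, $P_t\phi$ is lower semicontinuous. The bounded random variables $\phi(X_{t'+t})-P_t\phi(X_{t'})$ are orthogonal for values of $t'$ at distance more than $t$. Their time averages therefore tend to zero almost surely. We use this for rational $t$ and for the countably many functions $\phi=\min(1,n\operatorname{dist}(\cdot,O^c))$, where $O$ is a finite union of sets from a countable basis of the topology.

Take such a trajectory, global, for which the conclusion fails. Its empirical measures have a limit point $\nu$ on $H^{s_0}$ satisfying \eqref{moment}, and $\int P_t\phi\,d\nu\le\int\phi\,d\nu$ for the above $t$ and $\phi$. By continuity of paths, this extends to all $t$, so that $\nu P_t\le\nu$. It follows that $\E_\nu\int_0^{t\wedge t_*}\|X\|_2^2\,dt'<\infty$. By \eqref{blow}, $\nu P_t$ has mass one. Thus $\nu$ is invariant, which contradicts Theorem~\ref{main}.
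\end{proof}

\subsection{Transfer to high frequencies}
Since $\cE$ is not conserved, this growth could a priori be due to undamped low modes. The next result shows that it takes place above every frequency.

\begin{theorem}\label{cascade}
Let $d\in\{2,3\}$, assume \eqref{gen}, and set $p=32p_0$. For every initial datum in $H^s$, the solution of \eqref{S} or \eqref{W} almost surely either blows up in finite time or satisfies
$$\forall K\geq1,\qquad\lim_{t\to\infty}\frac1t\int_0^t\|\Pi_K^\perp X\|_s^{p}\,dt'=\infty .$$
\end{theorem}

The first alternative is there to cover the focusing case $\kappa<0$, and it makes the proof independent of the global Cauchy theory. We stress that the exponents are large, that we obtain no rate of growth, and that invariant measures of low regularity or without moments are not excluded.

\begin{proof}
Fix an integer $K$, and set $\cM=1+\cE$ and $\cY=1+\|\Pi_K^\perp X\|_s$. Constants may depend on $K$ and on the trajectory. We have $\|\Pi_KX\|_s^2+|\ell|^2\le C\cM$. By time change and the law of the iterated logarithm, a continuous local martingale $m$ almost surely satisfies
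\begin{equation}\label{lil}
\sup_{[0,t]}|m|\le C_\eta(1+[m]_t)^{\frac12+\eta}\qquad\text{for all }t\text{ and all }\eta>0 .
\end{equation}
Only countably many martingales appear below. Consider a global trajectory which satisfies \eqref{lil} for all of them, as well as the conclusion of Proposition~\ref{growth}, but not that of the theorem. Then $\int_0^t\cY^p\le Ct$ for arbitrarily large $t$. Choosing suitable points in $[t/2,t]$, we find $t_n\to\infty$ with $\int_0^{t_n}\cY^p\le Ct_n$ and $\cY(t_n)\le C$. Set
$$A_n=\int_0^{t_n}\cM^{p_0}\,dt,\qquad \mathbf A_n(f)=\frac1{A_n}\int_0^{t_n}\cM^{p_0}f(X)\,dt .$$
Each $\mathbf A_n$ is a probability measure, and $A_n/t_n\to\infty$ by Proposition~\ref{growth}. We call $f$ \emph{negligible} if $\mathbf A_n(|f|)\to0$.

\smallskip\noindent\emph{Step 1: weighted averages.}
By H\"older's inequality,
\begin{equation}\label{neg}
\mathbf A_n(\cM^{-\frac14}\cY^8)\le(Ct_n/A_n)^{\frac1{4p_0}}\to0 .
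\end{equation}
By \eqref{tau} and It\^o's formula, $d\cM^{p_0+1}\le\cM^{p_0}(C-|\ell|^2)\,dt+dm$, with $d[m]\le C\cM^{2p_0}|\ell|^2dt$. Let $\Sigma_n=\sup_{[0,t_n]}\cM^{p_0+1}+\int_0^{t_n}\cM^{p_0}|\ell|^2$. Then $[m]_{t_n}\le C\Sigma_n^{2-1/(p_0+1)}$, and \eqref{lil} gives $\Sigma_n\le CA_n$, that is,
\begin{equation}\label{sup}
\sup_{[0,t_n]}\cM^{p_0+1}\le CA_n,\qquad \mathbf A_n(|\ell|^2)\le C .
\end{equation}
In particular, $\cM^{-1/4}(1+|\ell|)\cY^4$ and $\cM^{-1}(1+|\ell|^2)\cY^4$ are negligible. We claim that, for the smooth functions $f$ on $H^4$ used below,
\begin{equation}\label{stat}
|f|+\sum_j|\partial_jf|\le C\cY^4\ \Longrightarrow\ \mathbf A_n(\LL f)\to0 .
\end{equation}
Apply It\^o's formula to $\cM^{p_0}f$ on $[0,t_n]$. The drift is $\cM^{p_0}\big(\LL f+O(\cM^{-1}(1+|\ell|^2)\cY^4)\big)$. The boundary terms are $o(A_n)$ by \eqref{sup}. The quadratic variation is at most
$$C\int_0^{t_n}\cM^{2p_0}\cY^8\,dt\le CA_n\sup_{[0,t_n]}\cM^{p_0+\frac14}\le CA_n^{2-\frac3{4(p_0+1)}},$$
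so the martingale is $o(A_n)$ as well. This proves \eqref{stat}.

\smallskip\noindent\emph{Step 2: the wave equation.}
The pair $(w,w')=(\cM^{-1/4}\Pi_{3K}u,\cM^{-1/2}\Pi_{3K}v)$ is bounded. Let $\pi$ be a limit point of its laws under $\mathbf A_n$. By \eqref{neg}, \eqref{sup} and $0\in\cZ$, on the support of $\pi$ we have
\begin{equation}\label{shell}
w,w'\in E_K,\qquad\int w'=0,\qquad\int\tfrac12w'^2+\tfrac14w^4=1 .
\end{equation}
For a monomial $\phi$ and $f=\cM^{-1/4}\phi(w,w')$, we find
$$\LL f=\la w',\nabla_w\phi\ra-\la\Pi_{3K}w^3,\nabla_{w'}\phi\ra+O(\cM^{-\frac14}\cY^3).$$
By \eqref{stat}, $\pi$ is invariant under the flow of $\ddot w=-\Pi_{3K}w^3$. Its support thus contains a solution of $\ddot w=-w^3$ satisfying \eqref{shell} at all times. Let $k$ be a frequency of maximal length occurring in this solution. The coefficient of $w^3$ at the frequency $3k$ is $\hat w_k^3$, so that $k=0$. Hence $w$ does not depend on $x$. Then $w'=0$ at all times, and therefore $w=0$, which contradicts \eqref{shell}.

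\smallskip\noindent\emph{Step 3: the Schr\"odinger equation.}
Set $w=\cM^{-1/2}u$, $\nn=|u|^2$, $\bar\nn=\int\nn=2\cM-2$, and
$$\cU=\cM^{-1}\int(\nn-\bar\nn)^2,\qquad I(u)=\int\im(\bar u\nabla u)\cdot\nabla\Delta^{-1}(\nn-\bar\nn).$$
The quartic form $I'(u)=DI(u)(i\Delta u)$ is continuous on $H^4$. It vanishes on the plane waves $ce^{ik\cdot x}$, since $I$ does and since the linear flow preserves them. Along the field $-i\kappa|u|^2u$, the derivatives of $\nn$ and $\im(\bar u\nabla u)$ are $0$ and $-\kappa\nn\nabla\nn$. Hence
$$\LL\big(I(w)\big)=\frac\kappa2\cM^{-2}\int(\nn+\bar\nn)(\nn-\bar\nn)^2+I'(\Pi_Kw)+O\big(\cM^{-\frac12}(1+|\ell|)\cY^4\big).$$
We have $\bar\nn\geq\cM$ when $\cM\geq2$, and $\cU\le C\cM^{-1/4}\cY^4$ otherwise. So \eqref{stat} yields
\begin{equation}\label{mor}
\mathbf A_n(\cU)\le C\mathbf A_n\big(|I'(\Pi_Kw)|\big)+o(1).
\end{equation}
The right-hand side is bounded. The variance $\cU/\cM$ of $|w|^2$ therefore tends to zero in $\mathbf A_n$-probability. Every limit law of $\Pi_Kw$ is thus carried by trigonometric polynomials of constant modulus, and these are plane waves. Returning to \eqref{mor}, we find that $\cU$ is negligible.

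The function $H=\frac12\int|\nabla u|^2+\frac\kappa4\int(\nn-\bar\nn)^2$ is conserved by $F$, and so is $\cR=H/\cM$. As $|\sigma_j|$ is constant,
$$\partial_jH=\la\nabla u,\nabla\sigma_j\ra+\kappa\int(\nn-\bar\nn)\re(\bar u\sigma_j),\qquad
\sum_j\partial_j^2H=\kappa\tau\bar\nn+O(1+|\ell|^2).$$
Where $\cR$ is bounded, it follows that $\cU\le C\cY^2$ and
$$\partial_j\cR=O(\cM^{-\frac12}+\cU^{\frac12}),\qquad\sum_j\partial_j^2\cR=2\kappa\tau+O\big(\cM^{-1}(1+|\ell|^2)+\cU\big).$$
Take $\theta\in C_0^\infty(\R)$ with $\theta'=1$ on $[-K^2-1,K^2+1]$. By \eqref{sup}, $\LL\theta(\cR)-2\kappa\tau T\theta'(\cR)$ is negligible. Since $|\cR|\le K^2+\cM^{-1}\cY^2+C\cU$, we get $\mathbf A_n(\LL\theta(\cR))\to2\kappa\tau T\neq0$. This contradicts \eqref{stat}.
\end{proof}

\section{Elements of the proof}\label{elements}

This section establishes the bracket condition used above, and then Proposition~\ref{key}. The constants $C$ do not depend on $N$.

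\subsection{A nonlinear Kalman condition}

\begin{lemma}\label{bracket}
Let $\cN$ be a real subspace of $\cV$ which contains the $\sigma_j$, is stable under the $\partial_j$, and contains $[F,h]$ for every shear $h\in\cN$. Then $\cT\subset\cN$.
\end{lemma}

\begin{proof}
For \eqref{S}, let $e\in\cT\cap\cN$, and let $\sigma,\sigma'$ belong to the real span of the $\sigma_j$, which is a complex vector space. Then $\cN$ contains
$$\partial_\sigma\partial_{\sigma'}[F,e]=2i\kappa\big(\sigma\sigma'\bar e+2\re(\sigma\bar\sigma')e\big).$$
Adding the same expression for $(i\sigma,i\sigma')$, we get $i\re(\sigma\bar\sigma')e\in\cN$. Thus $\cT\cap\cN$ is stable under multiplication by $i\cos(k\cdot x)$ and $i\sin(k\cdot x)$, $k\in\cZ$, and in particular by $i$. It contains the constants, and we conclude by \eqref{gen}.

For \eqref{W}, assume that $(0,f)\in\cT\cap\cN$. Then $\cN$ contains $(f,0)=-[F,(0,f)]$, and also the shear $[F,(f,0)]=(0,f-\Delta f+3fu^2)$. For a shear $h=(0,R(u))$, we have
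$$[F,h]=(-R(u),R'(u)v),\qquad\partial_j[F,h]=(0,g_jR'(u)),$$
and the last field is again a shear. Applying this twice, once with the constant $g_j$, we get $(0,g_jf)\in\cN$ for all $j$. We start from $f=1$ and conclude by \eqref{gen}.
\end{proof}

\subsection{An almost conserved form for the linearized equation}
We use the same letter for a quadratic form and for its polarization.

\begin{lemma}\label{form}
There exist absolute integers $r\geq6$ and $n_0\geq1$, a constant $C_0\geq1$ independent of $N$, and quadratic forms $G$ on $E_N$, whose coefficients are continuous polynomials in $X\in H^{r-2}$, with the following properties. Setting $\lambda(X)=C_0(1+\|X\|_r^2)^{n_0}$, we have for all $X\in H^r$ and $z\in E_N$
\begin{gather}
\tfrac12\|z\|_0^2\le G(z)\le\lambda\|z\|_0^2,\qquad 2G(z,\D^{-4}z)\geq\|z\|_{-2}^2,\label{G1}\\
(\LL G)(z)+2G(z,\Pi_NDb(X)z)\le\lambda\|z\|_{-2}^2,\qquad T\sum_j(\partial_jG)(z)^2\le\lambda G(z)\|z\|_{-2}^2 .\label{G2}
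\end{gather}
Here $\LL$ and $\partial_j$ act on the variable $X$.
\end{lemma}

\begin{proof}
For a complex-linear operator $S$ on $E_N$, define $\bar Sz=\overline{S\bar z}$, and call $S$ symmetric if $S^*=\bar S$. Write $\{A,S\}=AS+SA$. We have
$$\Pi_NDF(X)z=-i(Az+f\bar z),\qquad A=\Lambda+V .$$
For \eqref{S}, $V$ and $f$ are the compressions to $E_N$ of $2\kappa|u|^2-1$ and $\kappa u^2$. For \eqref{W}, both are the compression of $\frac32\D^{-1/2}u^2\D^{-1/2}$. In each case $A=A^*=\bar A$, and $f$ is symmetric.

Let $\cO^m$ be the class of operators on $E_N$ which are finite sums of terms $S(X,\dots,X)$, with $S$ real-multilinear and such that, for every $M$, there is an $s$ for which the matrix of $S$ in the Fourier basis satisfies
$$|S(X_1,\dots,X_n)_{kl}|\le C(1+|k|)^m(1+|k-l|)^{-M}\|X_1\|_s\cdots\|X_n\|_s .$$
All the data are required to be uniform in $N$. These classes are stable under conjugation and adjoints, and $\cO^m\cO^{m'}\subset\cO^{m+m'}$. They are stable under $\partial_j$ and $\LL$, because $b\in\cV$. By Schur's test, an element of $\cO^m$ maps $H^t$ to $H^{t-m}$, with norm bounded by a polynomial in some $\|X\|_s$. If $\alpha\in\{1,2\}$ is the order of $\Lambda$, then $V\in\cO^0$ and $f\in\cO^{\alpha-2}$. For symmetric $R\in\cO^m$, the equation $\{\Lambda,S\}=R$ has a unique solution, which is symmetric and lies in $\cO^{m-\alpha}$.

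Define $S=S_1+S_2+S_3$ by
$$\{\Lambda,S_1\}=2f,\qquad\{\Lambda,S_{j+1}\}=i\LL S_j-\{V,S_j\},\quad j=1,2 .$$
Then $S_j\in\cO^{-1-j}$ is symmetric, and
\begin{equation}\label{homol}
\LL S+i\{A,S\}-2if=\LL S_3+i\{V,S_3\}\in\cO^{-4} .
\end{equation}
Let $G_0(z)=\|z\|_0^2+\la S\bar z,z\ra+\frac12\la S\bar Sz,z\ra$. Differentiating, we obtain
$$(\LL G_0)(z)+2G_0(z,\Pi_NDF(X)z)=\la R_1z,z\ra+\la R_2\bar z,z\ra,$$
with
$$R_1=\tfrac12\LL(S\bar S)+\tfrac i2(AS\bar S-S\bar SA)+i(S\bar f-f\bar S),\qquad R_2=\LL S+i\{A,S\}-2if-iS\bar Sf .$$
By \eqref{homol}, $R_2\in\cO^{-4}$ and $\{A,S\}-2f\in\cO^{-2}$. Hence
$$AS\bar S-S\bar SA=\{A,S\}\bar S-S\overline{\{A,S\}}\in2(f\bar S-S\bar f)+\cO^{-4},$$
so that $R_1\in\cO^{-4}$ too.

We have $|G_0(z,z')-\la z,z'\ra|\le c(X)\|z\|_{-2}\|z'\|_0$, where $c(X)=C(1+\|X\|_{s}^2)^{n}$ for some integers $s$ and $n$. Set $G(z)=G_0(z)+c(X)^2\|z\|_{-2}^2$. Taking $z'=z$ and $z'=\D^{-4}z$ gives the two lower bounds in \eqref{G1}. In the first expression of \eqref{G2}, the added term contributes at most a polynomial times $\|z\|_{-2}^2$, since $i\Lambda$ is skew-adjoint on $H^{-2}$. So does the friction $Db-DF$, which is bounded from $H^{-2}$ to $H^2$. Finally, $|(\partial_jG)(z)|$ is at most a polynomial times $\|z\|_0\|z\|_{-2}$. Only finitely many polynomial bounds have been used, and we choose $r$, $n_0$ and $C_0$ accordingly.
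\end{proof}

\subsection{Finite-dimensional approximation of an invariant measure}
We set
$$q=12n_0,\qquad s_0=2r+7,\qquad p_0=2n_0q,$$
and from now on $\nu$ is an invariant measure satisfying \eqref{moment}. Let
$$\eps=N^{-2r-4},\qquad\Gamma=\D^{-7/2},\qquad\lambda_N=(\lambda^{-1}+N^{-1})^{-1}.$$
Since $d\le3$, $\Gamma$ is of trace class. Moreover $\frac12\le\lambda_N\le\min(\lambda,N)$, and $\log\lambda_N$ is Lipschitz on $H^r$, uniformly in $N$.

\begin{lemma}\label{approx}
For each large $N$, there exist a random variable $X$ with law $\nu$, and random variables $Y$ and $a$ in $E_N$, such that
\begin{equation}\label{Ya}
\E\|Y-X\|_r^{2q}\le CN^{-2q},\qquad\E\big[\lambda_N(Y)^{-1}\|a\|_2^2\big]\le C,
\end{equation}
and such that $Y$ has a smooth positive density $\rho$ with $\nabla\log\rho$ bounded. Moreover, setting
$$\beta=\nabla\log\rho(Y),\qquad\zeta=\eps\beta,\qquad\mathbf j=b_N(Y)-\tfrac12Q\beta-\eps\lambda_N(Y)\Gamma\zeta+\eps a,$$
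we have, for all $\phi\in C^1(E_N)$ with bounded gradient,
\begin{equation}\label{current}
\E\la\mathbf j,\nabla\phi(Y)\ra=0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $X_t$ be the stationary solution with law $\nu$, and let $\widetilde W$ be an independent Brownian motion in $E_N$. Define $Y=\Pi_NX+\eps Z$, where $Z_0=0$ and
$$dZ=\big(\Pi_NDb(X)Z-(q+1)\lambda(X)\D^{-4}Z\big)dt+\sqrt{2\lambda_N(Y)}\,\Gamma^{\frac12}d\widetilde W .$$
The coefficients are Lipschitz in $Z$, so the solution is global. By Lemma~\ref{form} and $\Tr\Gamma<\infty$, the drift of $G(Z)^k$, for $1\le k\le q$, is at most
\begin{equation}\label{drift}
G(Z)^{k-1}\lambda(X)\big(-\|Z\|_{-2}^2+C\lambda_N(Y)\big).
\end{equation}
Let $\E_t$ denote the expectation averaged over the times in $[0,t]$. For $k=q$, \eqref{G1} and Young's inequality bound \eqref{drift} by $-C^{-1}N^{-4}G(Z)^q+CN^{5q-4}\lambda(X)^q$. Localizing, and using $G\geq0$ and \eqref{moment}, we get
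\begin{equation}\label{Zq}
\E_t\|Z\|_0^{2q}\le CN^{6q},\qquad\text{hence}\qquad\E_t\|Y-X\|_r^{2q}\le CN^{-2q}.
\end{equation}
The case $k=1$ then gives $\E_t[\lambda(X)\|Z\|_{-2}^2]\le C\E_t[\lambda(X)\lambda(Y)]\le C$. The ratio $\lambda(X)/\lambda_N(Y)$ is bounded on the event where $\lambda(X)\le N$ and $\|Y-X\|_r\le1$. The complement of this event has probability $O(N^{-12})$. With H\"older's inequality and \eqref{Zq} on the complement, we obtain
\begin{equation}\label{Z2}
\E_t\big[\lambda_N(Y)^{-1}\lambda(X)^2\|Z\|_{-2}^2\big]\le C .
\end{equation}

The drift of $Y$ is $b_N(Y)+\eps a_0$, where $a_0=-(q+1)\lambda(X)\D^{-4}Z+a_1$ and
$$a_1=\eps^{-1}\Pi_N\big(b(X)+\eps Db(X)Z-b(Y)\big).$$
The linear part of $b$ cancels in $a_1$, so that
$$\|a_1\|_2\le C(1+\|X\|_2+\eps\|Z\|_2)^2\big(\eps\|Z\|_2^2+\eps^{-1}\|\Pi_N^\perp X\|_2\big).$$
By \eqref{Zq} and the choice of $\eps$ and $s_0$, we have $\E_t\|a_1\|_2^2\le C$.

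For fixed $N$, the laws of $(X,Z)$ under $\E_t$ are tight. We take for $(X,Z)$ a limit point as $t\to\infty$. The above bounds persist, and It\^o's formula gives
$$\E\big[\Tr(\mathsf A(Y)\nabla^2\phi(Y))+\la b_N(Y)+\eps a_0,\nabla\phi(Y)\ra\big]=0,\qquad\phi\in C_0^\infty(E_N),$$
where $\mathsf A=\frac12Q+\eps^2\lambda_N\Gamma$. We now use a theorem of Bogachev, Krylov and R\"ockner~\cite{BKR}. Suppose that a probability measure $\mu$ on a Euclidean space satisfies $\int(\Tr(\mathsf A\nabla^2\phi)+\la c,\nabla\phi\ra)\,d\mu=0$ for all $\phi\in C_0^\infty$, with $\mathsf A$ bounded, Lipschitz and uniformly elliptic, and $c\in L^2(\mu)$. Then $\mu$ has a density whose square root is in $W^{1,2}$. After conditioning the drift on $Y$, this applies to the law of $Y$, so that $\beta$ is defined and square integrable. An integration by parts gives \eqref{current} for $\phi\in C_0^\infty$, with $a=a_0-\eps\Gamma\nabla\lambda_N(Y)$. The last term is $O(\eps N^{r+1})$ in $H^2$, so \eqref{Ya} follows from \eqref{Zq} and \eqref{Z2}. As $\mathbf j$ is integrable, \eqref{current} extends to all $C^1$ functions with bounded gradient.

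It remains to regularize the density. We replace $Y$ by $Y+\delta\eta$, where $\eta$ is independent, with density proportional to $\exp(-(1+|y|^2)^{1/2})$. The new density is smooth and positive, and its logarithmic gradient is bounded by $1/\delta$. The identity \eqref{current} remains true with the same $\mathbf j$. The new $\beta$ is $\E[\beta\,|\,Y+\delta\eta]$, which tends to $\beta$ in $L^2$ as $\delta\to0$, as one sees by approximating $\beta$ by Lipschitz functions of $Y$. We redefine $a$ so that the formula for $\mathbf j$ still holds. This changes $a$ by a term tending to zero in $L^2$, and it suffices to take $\delta$ small, depending on $N$.
\end{proof}

Take $\phi=\log\rho$ in \eqref{current}. Since $\E\la b_N(Y),\beta\ra=\tau$ by \eqref{tau}, we get
$$\tfrac12\E\la Q\beta,\beta\ra+\E\big[\lambda_N(Y)\|\zeta\|_{-7/4}^2\big]=\tau+\E\la a,\zeta\ra .$$
By \eqref{Ya} and the Cauchy-Schwarz inequality, it follows that
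\begin{equation}\label{fisher}
\E\la Q\beta,\beta\ra+\E\big[\lambda_N(Y)\|\zeta\|_{-7/4}^2\big]\le C .
\end{equation}
To recover the exact constant of \eqref{trace}, we need to know that $\rho$ does not oscillate at the scale $\eps$.

\subsection{Absence of oscillations}

\begin{proposition}\label{flat}
Along a subsequence $N\to\infty$, we have $\|\rho(\cdot-\eps e)-\rho\|_{L^1(E_N)}\to0$ for every $e\in\cT$.
\end{proposition}

Let $\psi=\sqrt\rho$, and let $g(w)=ce^{-|w|^2/2\eps}$ be normalized in $L^2(E_N)$. Notice that
\begin{equation}\label{gauss}
\int\|w\|_r^2\,g(w)^2\,dw\le C\eps N^{2r+3}=C/N .
\end{equation}
We consider the probability measure on $E_N\times E_N$ given by
$$d\mm_N=(2\pi\eps)^{-\dim E_N}\Big|\int\psi(y')g(y'-y)e^{-i\la y',\xi\ra/\eps}\,dy'\Big|^2dy\,d\xi .$$
Its first marginal $\rho*g^2$ converges weakly to $\nu$ on $H^r$, and $\int\|\xi\|_{-7/4}^2\,d\mm_N\le C$ by \eqref{fisher}. Along a subsequence, $\mm_N$ therefore converges weakly to a probability measure $\mm$ on $H^r\times H^{-2}$. The bound \eqref{fisher} also gives $\|\psi(\cdot-t\sigma_j)-\psi\|_{L^2}\le C|t|$. By Plancherel's formula, and then passing to the limit,
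\begin{equation}\label{TV}
\|\mm(\cdot-t\sigma_j,\cdot)-\mm\|_{\mathrm{TV}}\le C|t| .
\end{equation}
The next lemma is the transport equation for $\mm$, in the weak form that we need.

\begin{lemma}\label{transport}
Let $\chi(y)=\chi_0(\|y\|_r^2)\chi_1(y)$, where $\chi_0\in C_0^\infty(\R)$ and $\chi_1$ is a test function. For all $0<\delta<1$ and all shears $h$,
$$\Big|\int\chi(y)\la[b,h](y),\xi\ra e^{i\la h(y),\xi\ra}\,d\mm\Big|\le C_{\chi,\delta}+C_\chi\sqrt\delta\,\sup_{\supp\chi}\|[b,h]\|_2,$$
where the constants do not depend on $h$.
\end{lemma}

\begin{proof}
Set $h_N=\Pi_Nh$, $\Phi(y)=y-\eps h_N(y)$ and $\rho_\Phi=\rho\circ\Phi$. From the form of the shears, $\Phi$ is a volume preserving diffeomorphism of $E_N$, $(D\Phi)^{-1}=1+\eps Dh_N$, and $Dh_N\sigma_j=0$. The terms $o(1)$ below refer to $N\to\infty$, with $h$, $\chi$ and $\delta$ fixed.

\smallskip\noindent\emph{Step 1.} The field $U=\chi[b,h]$ is Lipschitz from $H^r$ to $H^2$, with bounded support. We claim that
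\begin{equation}\label{limit}
i\int\la U,\xi\ra e^{i\la h,\xi\ra}\,d\mm=\lim_N\int\sqrt{\rho_\Phi}\,\la U,\eps\nabla\sqrt\rho\,\ra\,dy .
\end{equation}
By uniform integrability and Plancherel's formula, the left-hand side is the limit of
$$\iint\big\la U(y),\eps\nabla_{y'}\big(\psi(y')g(y'-y)\big)\big\ra\,\psi(y'-\eps h_N(y))\,g(y'-y-\eps h_N(y))\,dy'dy .$$
We have $\eps\nabla g(w)=-wg(w)$ and $g(w+\eps e)=g(w)e^{-\la w,e\ra-\eps|e|^2/2}$. By the Cauchy-Schwarz inequality and \eqref{gauss}, we may thus drop the derivative of $g$ and the shift in $g$, up to $o(1)$. With $y=y'+w$, there remains
$$\int g(w)^2\Big(\int\la U(y'+w),\eps\nabla\psi(y')\ra\,\psi\big(y'-\eps h_N(y'+w)\big)\,dy'\Big)dw .$$
For fixed $w$ and $0\le t\le1$, the field $(1-t)h+th(\cdot+w)$ is a shear, and so defines a volume preserving map as above. Together with \eqref{fisher}, this shows that the inner integral is bounded, and that it differs from its value at $w=0$ by $O(\|w\|_r)$ when $\|w\|_r\le1$. Now \eqref{limit} follows from \eqref{gauss}.

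\smallskip\noindent\emph{Step 2.} By \eqref{current}, $\dv(\rho(b_N+\omega))=0$ in the weak sense, where $b_N(Y)+\omega(Y)=\E[\mathbf j\,|\,Y]$. Pulling back by $\Phi$, we get
$$\dv\big(\rho_\Phi(b_N+\eps U_N+\omega_\Phi)\big)=0,$$
where $b_N+\eps U_N=(D\Phi)^{-1}b_N\circ\Phi$ and $\omega_\Phi=(D\Phi)^{-1}\omega\circ\Phi$. Since $\dv b_N$ is constant, $\dv U_N=0$. Moreover $U_N-[b,h]\to0$ in $H^2$, uniformly on $E_N\cap\supp\chi$.

Let $|\theta|_*^2=\la Q\theta,\theta\ra+\eps^2\|\theta\|_{-7/4}^2$, and let $|\cdot|^*$ be the dual norm. For $N$ large, depending on $h$, the transposes of $(D\Phi)^{\pm1}$ have norm at most $2$ for $|\cdot|_*$ on $\supp\chi$. Indeed $Dh_N\sigma_j=0$, and $Dh_N$ is bounded on $H^{7/4}$ there. For such $N$, the set $\Phi(E_N\cap\supp\chi)$ also lies in a ball of $H^r$ which depends only on $\chi$. As $\lambda_N$ is uniformly bounded on balls, \eqref{Ya} and \eqref{fisher} give
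\begin{equation}\label{local}
\int_{\supp\chi}\rho\big(|\nabla\log\rho|_*+|\omega|^*\big)^2+\rho_\Phi\big(|\nabla\log\rho_\Phi|_*+|\omega_\Phi|^*\big)^2\le C_\chi .
\end{equation}
Finally, $|\nabla\chi|_*\le C_\chi$ and $\eps\la U_N,\nabla\chi\ra=o(1)$, because $\eps N^r\to0$. Also $|\la b_N,\nabla\chi\ra|\le C_\chi$, because $i\Lambda$ is skew-adjoint on $H^r$.

\smallskip\noindent\emph{Step 3.} Set $\rho_1=\rho+\delta\rho_\Phi$, $\rho_2=\rho_\Phi+\delta\rho$ and $\varphi=\sqrt{\rho_2/\rho_1}\in[\delta^{1/2},\delta^{-1/2}]$. The vector fields
$$\rho_1b_N+\delta\eps\rho_\Phi U_N+\rho\omega+\delta\rho_\Phi\omega_\Phi,\qquad\rho_2b_N+\eps\rho_\Phi U_N+\rho_\Phi\omega_\Phi+\delta\rho\omega$$
are divergence free. We test the first against $\chi\varphi$ and the second against $\chi\varphi^{-1}$, and we add. Since $\rho_1\nabla\varphi+\rho_2\nabla\varphi^{-1}=0$, the terms with $b_N$ add up to $2\int\sqrt{\rho_1\rho_2}\,\la b_N,\nabla\chi\ra$, which is bounded by $C_\chi$. The terms with $\omega$ and $\omega_\Phi$ are bounded by $C_{\chi,\delta}$, by \eqref{local} and the inequality
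$$(\rho+\rho_\Phi)|\nabla\varphi^{\pm1}|_*^2\le C_\delta\big(\rho|\nabla\log\rho|_*^2+\rho_\Phi|\nabla\log\rho_\Phi|_*^2\big).$$
Integrating by parts in the remaining terms, we obtain
\begin{equation}\label{rem}
\Big|\int\chi\,(\delta\varphi+\varphi^{-1})\la U_N,\eps\nabla\rho_\Phi\ra\Big|\le C_{\chi,\delta}.
\end{equation}
Now
$$(\delta\varphi+\varphi^{-1})\nabla\rho_\Phi=2\sqrt{\rho_1}\,\nabla\sqrt{\rho_2}+\delta(\varphi\nabla\rho_\Phi-\varphi^{-1}\nabla\rho),$$
and both $\sqrt{\rho_1}-\sqrt\rho$ and $\sqrt{\rho_2}-\sqrt{\rho_\Phi}$ have $L^2$ norm at most $\sqrt\delta$. In \eqref{rem}, we drop the last term of this identity, replace $\sqrt{\rho_1}$ by $\sqrt\rho$, integrate by parts, and replace $\sqrt{\rho_2}$ by $\sqrt{\rho_\Phi}$. By \eqref{local}, the total error is at most $C_\chi\sqrt\delta\sup_{\supp\chi}\|U_N\|_2+o(1)$. The integral becomes $-2\int\chi\sqrt{\rho_\Phi}\,\la U_N,\eps\nabla\sqrt\rho\,\ra$, and we conclude by \eqref{limit}.
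\end{proof}

\begin{proof}[Proof of Proposition~\ref{flat}]
Let $\cN$ be the space of $h\in\cV$ such that $\la h(y),\xi\ra=0$ for $\mm$-almost every $(y,\xi)$. We check the assumptions of Lemma~\ref{bracket}.

First, $\int\la\sigma_j,\xi\ra^2d\mm_N\le C\eps$ by \eqref{fisher}, so that $\sigma_j\in\cN$.

Next, let $h\in\cN$. By \eqref{TV}, the cubic polynomial $t'\mapsto\la h(y+t'\sigma_j),\xi\ra$ vanishes at $0$, $t$, $2t$ and $3t$, hence identically, outside a set of measure $O(t)$. Letting $t\to0$, we get $\partial_jh\in\cN$.

Finally, let $h\in\cN$ be a shear. We apply Lemma~\ref{transport} to $Rh+e$, with $e\in\cT$, divide by $R$, and let $R\to\infty$ and then $\delta\to0$. This gives
$$\int\chi(y)\la[b,h](y),\xi\ra e^{i\la e,\xi\ra}\,d\mm=0$$
for all $\chi$ and $e$. Hence the finite signed measure $\la[b,h],\xi\ra\mm$ vanishes. Since $[b,h]-[F,h]=\sum_j\ell_j(h)\sigma_j$, we obtain $[F,h]\in\cN$.

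By Lemma~\ref{bracket}, $\mm$ is carried by $\{\xi=0\}$. For $e\in\cT$, it follows that
$$e^{-\eps|e|^2/4}\int\psi(y)\psi(y-\eps e)\,dy=\int e^{i\la e,\xi\ra}\,d\mm_N\to1 .$$
Thus $\psi(\cdot-\eps e)-\psi\to0$ in $L^2$, which implies the proposition.
\end{proof}

\subsection{The entropy balance}

\begin{proof}[Proof of Proposition~\ref{key}]
Fix $K\geq1$, and let $N\to\infty$ along the subsequence of Proposition~\ref{flat}. The terms $o(1)$ may depend on $K$, but the constants $C$ do not. Let $\eta$ be a standard Gaussian vector in $E_K$, independent of the variables of Lemma~\ref{approx}. Let $\rho'$ be the density of $Y'=Y+\eps\eta$, and set
$$\beta'=\nabla\log\rho'(Y')=\E[\beta\,|\,Y'],\qquad\zeta'=\eps\beta' .$$
By \eqref{fisher}, $\E\|\zeta'\|_{-7/4}^2\le C$. A Gaussian integration by parts gives $\Pi_K\zeta'=-\E[\eta\,|\,Y']$. Hence all the moments of $\Pi_K\zeta'$ are bounded uniformly in $N$. Since $\E\eta=0$, Proposition~\ref{flat} yields
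$$\E|\Pi_K\zeta'|=\int\big|\E[\eta\,\rho(y-\eps\eta)]\big|\,dy\le\E\big[|\eta|\,\|\rho(\cdot-\eps\eta)-\rho\|_{L^1}\big]\to0 .$$
Consequently,
\begin{equation}\label{low}
\E|\Pi_K\zeta'|^4\to0 .
\end{equation}

We apply \eqref{current} to $\phi=\log\rho'(\cdot+\eps\eta)$ and average over $\eta$. This gives
\begin{equation}\label{balance}
\tfrac12\E\la Q\beta',\beta'\ra+\E\big[\lambda_N(Y)\la\Gamma\zeta,\zeta'\ra\big]=\E\la b_N(Y),\beta'\ra+\E\la a,\zeta'\ra .
\end{equation}
We have $|\lambda_N(Y')-\lambda_N(Y)|\le C_KN\eps|\eta|$ and $|\lambda_N(Y')^{-1}-\lambda_N(Y)^{-1}|\le C_K\eps|\eta|$. As $\eta$ is independent of $(\zeta,a)$ and $\E\|a\|_2^2\le CN$, it follows that
$$\E\big[\lambda_N(Y)\la\Gamma\zeta,\zeta'\ra\big]=J+o(1),\qquad\E\big[\lambda_N(Y')^{-1}\|a\|_2^2\big]\le C+o(1),$$
where $J=\E[\lambda_N(Y')\|\zeta'\|_{-7/4}^2]$. Expanding $b_N$ around $Y'$ and using \eqref{tau}, we find
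$$\E\la b_N(Y),\beta'\ra=\tau-\E\la Db_N(Y')\eta,\zeta'\ra+o(1)=\tau+\E\la Db_N(Y')\Pi_K\zeta',\zeta'\ra+o(1).$$
The last expectation tends to zero by \eqref{low}, since $\|Db_N(y)e\|_2\le C_K(1+\|y\|_2)^2|e|$ for $e\in E_K$. Likewise, $\E\la a,\Pi_K\zeta'\ra\to0$ by \eqref{Ya} and \eqref{low}. For the high frequencies,
$$|\E\la a,\Pi_K^\perp\zeta'\ra|\le K^{-\frac14}\E\big[\|a\|_2\|\zeta'\|_{-7/4}\big]\le J+CK^{-\frac12}+o(1).$$
Inserting these estimates in \eqref{balance}, we obtain the counterpart of \eqref{trace}:
\begin{equation}\label{second}
T\sum_j\E\la\sigma_j,\beta'\ra^2=\tfrac12\E\la Q\beta',\beta'\ra\le\tau+CK^{-\frac12}+o(1).
\end{equation}

On the other hand, $\int|\ell|^2d\nu=T\tau$ by \eqref{tau} and the invariance of $\nu$. An integration by parts gives $\sum_j\E[\ell_j(Y')\la\sigma_j,\beta'\ra]=-\tau$. With \eqref{second}, we deduce that
$$\sum_j\E\big(T\la\sigma_j,\beta'\ra+\ell_j(Y')\big)^2\le T\tau-2T\tau+T\tau+CK^{-\frac12}+o(1)=CK^{-\frac12}+o(1).$$
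For a test function $\phi$, we have
$$\E\big[(T\partial_j\phi-\ell_j\phi)(Y')\big]=-\E\big[\phi(Y')\big(T\la\sigma_j,\beta'\ra+\ell_j(Y')\big)\big].$$
The law of $Y'$ converges to $\nu$, so that $|\int(T\partial_j\phi-\ell_j\phi)\,d\nu|\le CK^{-1/4}\sup|\phi|$. Since $K$ is arbitrary, Proposition~\ref{key} follows.
\end{proof}

\end{document}
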